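\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rem}[theo]{Remark}

\newcommand\SSy{\operatorname{SSy}}
\newcommand\dom{\operatorname{dom}}
\newcommand\pat{\operatorname{pat}}
\newcommand\Ram{\operatorname{Ram}}
\newcommand\HJ{\operatorname{HJ}}
\newcommand\cx{\mathcal{X}}
\newcommand\cs{\mathcal{S}}
\newcommand\cont{\mathfrak{c}}


\begin{document}
\title{On the representability of Scott sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
D. Scott proved in 1962 that every countable Scott set is the standard system of a model of Peano arithmetic. J. Knight and M. Nadel extended this to size $\aleph_1$, and so to all Scott sets under CH. Scott's problem asks whether it holds in general. We show that the answer is independent of ZFC. There is a counterexample whenever $2^{\aleph_1}<2^{\cont}$, in particular under Martin's axiom with the negation of CH. It is the union of a good directed diagram of countable standard systems.
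\end{abstract}

\maketitle

\section{Introduction}
The standard system of a nonstandard model of Peano arithmetic (PA) consists of the traces on $\omega$ of its definable sets. It is a Turing ideal satisfying weak K\"onig's lemma, and such families are called Scott sets. Scott \cite{Sc} proved that every countable Scott set arises in this way. \emph{Scott's problem} asks whether all of them do. Knight and Nadel \cite{KN} gave a positive answer for size $\aleph_1$, which settles the problem under CH. Gitman \cite{G} showed that, under PFA, the answer is positive for arithmetically closed Scott sets whose quotient by the finite sets is a proper forcing. The analogous problems for real closed fields and Presburger arithmetic have positive answers in ZFC \cite{DKLM}. We know of no earlier counterexample under any hypothesis.

We prove that if $\kappa\leq\cont$ and $2^{\aleph_1}<2^\kappa$, then some Scott set of size at most $\kappa$ is not a standard system (Theorem \ref{main}). Hence Scott's problem is independent of ZFC. Adding one Cohen real to any model of $\neg$CH yields a counterexample of size $\aleph_2$ (Theorem \ref{cohen}), so the bound of Knight and Nadel is optimal. Their theorem can be proved by iterating an extension lemma of Ehrenfeucht for countable models (see \cite{G}). We show in ZFC that this lemma fails for models of size $\aleph_1$ (Corollary \ref{ehr}). We do not decide whether $\neg$CH alone gives a counterexample.

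The construction has a point in common with Rosick\'y's treatment \cite{R} of the uniqueness theorems of Avil\'es and Brech \cite{AB}. There, following \cite{MRV}, a transfinite chain is replaced by a good directed diagram of small objects, and large objects are compared through their small pieces. We also use a directed diagram, although no theorem of these papers is needed. A chain of length greater than $\omega_1$ would force us to extend uncountable models. Instead, we index our Scott set by the finite subsets of a large set, which form an $\aleph_0$-good directed poset. Each piece comes from countable models, and a uniqueness lemma for their types provides the inclusions between the pieces. The models themselves need not fit together. Any single model for the whole Scott set would have to turn a family of relations, transitive only modulo finite sets, into true equivalence relations. A theorem of Luzin and a counting argument show that this can be impossible.

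Some other ingredients are classical. The link between closure under the jump and coded sequences descending to $\omega$ is due to Kirby and Paris \cite{KP}. The descending induction in Lemma \ref{ramsey} is modelled on Shelah's proof of the Hales--Jewett theorem \cite{Sh}. The fusion along the binary tree is in the manner of Mycielski \cite{My}, and the counting resembles Jones' lemma \cite{J}.

Section 2 recalls Scott sets and isolates the obstruction. Section 3 contains a lemma of finite Ramsey theory. The diagram is built in Section 4, and the counterexamples are derived in Section 5.

\section{Scott sets}
A \emph{Scott set} is a non-empty family $\cx$ of subsets of $\omega$, closed under joins and Turing reducibility, such that every infinite binary tree in $\cx$ has an infinite branch in $\cx$. A directed union of Scott sets is a Scott set. For a nonstandard model $N$ of PA, $\SSy(N)$ is the family of the sets $X\cap\omega$, where $X\subseteq N$ is definable. Definable always means definable with parameters. Tuples are coded by the Cantor pairing function $\langle-,-\rangle$, and \emph{almost all} means all but finitely many.

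\begin{rem}\label{facts}
We will use the following known facts.

(1) $\SSy(N)$ is a Scott set \cite{Sc}.

(2) If $\cs$ is a countable Scott set and $T\in\cs$ is a complete consistent extension of PA, then $T$ has a countable nonstandard model with standard system $\cs$ (see \cite{Ka}, Chapters 13 and 15).

(3) For every $T\subseteq\omega$, some countable Scott set contains $T$ but not its jump $T'$. This follows by iterating the relativized low basis theorem \cite{JS}.

(4) Every Scott set of size at most $\aleph_1$ is the standard system of a model of PA of size at most $\aleph_1$ \cite{KN}.
\end{rem}

\begin{defi}\label{system}
A \emph{system} on two disjoint sets $A,B$ consists of sets $U_x\subseteq\omega$ for $x\in A\cup B$ and sets $Z_{ab}\subseteq U_a\cap U_b$ for $a\in A$, $b\in B$. We require that $U_x\cap U_{x'}$ be finite whenever $x\neq x'$ are both in $A$ or both in $B$.

A \emph{solution} is a family $(g_x)_{x\in A\cup B}$ of functions with domain $\omega$ and arbitrary values such that, for all $a\in A$ and $b\in B$,
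$$
g_a(i)=g_b(i)\iff i\in Z_{ab}
$$
holds for almost all $i\in U_a\cap U_b$.
\end{defi}

\begin{defi}\label{carry}
A Scott set $\cx$ \emph{carries} a system if there are a set $K\subseteq\omega$, natural numbers $z_i$ ($i<\omega$), functions $f_x:K\to\omega$ ($x\in A\cup B$) and sets $G_{ab}\in\cx$ such that
\begin{enumerate}
\item[(C1)] the graph of $f_x$ is $\{(z,v)\mid\exists j\,(z,j,v)\in\Gamma_x\}$ for some $\Gamma_x\in\cx$,
\item[(C2)] for $z\in K$, we have $z\in G_{ab}$ iff $f_a(z)=f_b(z)$,
\item[(C3)] for $i\in U_a\cap U_b$, we have $z_i\in G_{ab}$ iff $i\in Z_{ab}$,
\item[(C4)] every $Y\in\cx$ with $K\subseteq Y$ contains $z_i$ for almost all $i$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{obstruction}
Let $\cx$ carry a system and let $N$ be a nonstandard model of PA with $\SSy(N)\subseteq\cx$.
\begin{enumerate}
\item If $\Gamma_x\in\SSy(N)$, then $f_x$ extends to a definable function $N\to N$.
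\item If $h_x:N\to N$ is a definable extension of $f_x$ for each $x\in A\cup B$, then the functions $g_x(i)=h_x(z_i)$ form a solution.
\end{enumerate}
In particular, a Scott set carrying a system without a solution is not a standard system.
\end{lemma}
\begin{proof}
(1) Let $\Gamma$ be definable with trace $\Gamma_x$. Put $h(z)=v$ if $\langle j,v\rangle$ is the least pair with $(z,j,v)\in\Gamma$, and $h(z)=0$ if there is no such pair. For $z\in K$ there is a standard such pair. So the least one is standard, and $h(z)=f_x(z)$.

(2) The set $X=\{z\in\omega\mid h_a(z)=h_b(z)\}$ belongs to $\SSy(N)$, hence to $\cx$. So $Y=\omega\setminus(X\triangle G_{ab})$ belongs to $\cx$, and $K\subseteq Y$ by (C2). By (C4), we have $z_i\in X$ iff $z_i\in G_{ab}$ for almost all $i$. Now apply (C3).
\end{proof}

\section{Boxes}
All objects in this section are finite. The \emph{pattern} $\pat(x)$ of a tuple $x\in\omega^S$ is obtained by keeping the zeros and replacing the non-zero values, in increasing order, by $1,2,\dots$. Thus two tuples have the same pattern iff they have the same zeros and their entries are ordered in the same way. An \emph{alphabet} is a finite subset of $\omega$ containing $0$.

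\begin{nota}\label{numbers}
(1) $\Ram(d,s,r,c)$ is the least $R\geq r$ with the following property. Let $|S|\leq s$ and $|V|\leq d$, let $\Sigma_\ell$ ($\ell\in V$) be alphabets of size at least $R$, and colour $\prod_{\ell\in V}\Sigma_\ell^S$ with at most $c$ colours. Then there are alphabets $\Sigma'_\ell\subseteq\Sigma_\ell$ of size $r$ such that the colour of $(x_\ell)\in\prod_\ell(\Sigma'_\ell)^S$ depends only on $(\pat(x_\ell))_{\ell\in V}$.

To see that it exists, identify each $\Sigma_\ell$ with an initial segment of $\omega$. Ramsey's theorem gives a set $H$ of $d(r-1)$ positive integers such that, for entries in $H\cup\{0\}$, the colour depends only on the pattern of the whole $V\times S$-tuple. Cut $H$ into consecutive pieces of size $r-1$, one for each $\ell$, and add $0$ to each piece.

(2) $\HJ(q,d,c)$ is the least $D\geq d$ with the following property. Let $1\leq|\Pi|\leq q$ and $|V|\geq D$, and colour $\Pi^V$ with at most $c$ colours. Then there are disjoint non-empty sets $W_1,\dots,W_d\subseteq V$, and $\pi_\ell\in\Pi$ for the remaining $\ell\in V$, such that all sequences which take the values $\pi_\ell$ and are constant on each $W_k$ have the same colour. It exists by the multidimensional Hales--Jewett theorem (see \cite{GRS}).

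(3) By recursion on $t$, let $\beta_t$ be the maximum of $t+2$ and the numbers $d_j,r_j$ for $j<t$. Put $\gamma_t=\beta_t^{\,t^2\beta_t}$, and
\begin{align*}
d(t,0)&=1,& d(t,e+1)&=\HJ\bigl(\beta_t^{\,t},\,d(t,e),\,2^{\gamma_t}\bigr),\\
r(t,0)&=t+3,& r(t,e+1)&=\Ram\bigl(\beta_t+d_t,\,t,\,r(t,e),\,2^{\gamma_t\beta_t^{\,td_t}}\bigr),
\end{align*}
where $d_t=d(t,t)$. Finally put $r_t=r(t,t)$. All these functions are recursive, and $d(t,e)$ and $r(t,e)$ are non-decreasing in $e$.
\end{nota}

Fix a finite injective partial function $\sigma$ on $\omega$ with $\sigma(n)\geq n$. The letter $n$ will range over $\dom\sigma$. An \emph{$n$-block} is a function $[0,d_n)\to[0,r_{\sigma(n)})$. A \emph{word} is a sequence $w=(w_n)_n$, where $w_n$ is an $n$-block.

\begin{defi}\label{box}
Let $S$ be a finite set. An \emph{$S$-box} consists, for each $n$, of
\begin{itemize}
\item a set $V_n\subseteq[0,d_n)$ of \emph{variables},
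\item alphabets $\Sigma_{n,\ell}\subseteq[0,r_{\sigma(n)})$ for $\ell\in V_n$,
\item sets $P_{u,n}$ of $n$-blocks, for $u\in S$, such that restriction to $V_n$ is a bijection $P_{u,n}\to\prod_{\ell\in V_n}\Sigma_{n,\ell}$.
\end{itemize}
Put $P_u=\prod_nP_{u,n}$. An \emph{instance} is a family $(w^u)_{u\in S}$ with $w^u\in P_u$. Its \emph{pattern at $n$} is the sequence of the patterns of the tuples $(w^u_n(\ell))_{u\in S}$, for $\ell\in V_n$. A \emph{refinement} is an $S$-box whose sets $V_n$ and $P_{u,n}$ are contained in the given ones.

The box has \emph{degree} $e$, with the set of \emph{levels} $\Lambda\subseteq\dom\sigma\cap[0,e)$, if $|S|\leq e$ and
\begin{enumerate}
\item[(B1)] $|V_n|\geq d(n,n-e)$ for $n\geq e$,
\item[(B2)] $|V_n|=1$ and $\sigma(n)\geq e$ for $n\in\Lambda$, and $V_n=\emptyset$ for all other $n<e$,
\item[(B3)] $|\Sigma_{n,\ell}|\geq r(\sigma(n),\sigma(n)-e)$ for all $n$ and all $\ell\in V_n$.
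\end{enumerate}
\end{defi}

We get a refinement by shrinking an alphabet, or by fixing the value of a variable to be $0$ and removing it from $V_n$. If $\sigma(n)>e$ for all levels $n$, then fixing all variables in $V_e$ turns a box of degree $e$ into one of degree $e+1$ with the same levels. We call this \emph{raising the degree}.

\begin{lemma}\label{ramsey}
Let $p$ be an $S$-box of degree $e$ such that $\sigma(n)>e$ for all its levels $n$, and let $\chi$ be a $2$-colouring of its instances. Then $p$ has a refinement of degree $e+1$, with the same levels, on which $\chi$ depends only on the patterns at the levels.
\end{lemma}
\begin{proof}
First fix all variables in $V_e$, if $e\in\dom\sigma$. Now $V_n\neq\emptyset$ implies $\sigma(n)>e$.

For $t>e$, the \emph{$t$-data} of an instance record, for each $n<t$,
\begin{itemize}
\item the values $w^u_n(\ell)$, for $u\in S$ and $\ell\in V_n$, if $\sigma(n)<t$,
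\item the pattern at $n$, if $\sigma(n)\geq t$.
\end{itemize}
Each of these at most $t$ records is a function $S\times V_n\to[0,\beta_t)$. So there are at most $\gamma_t$ possible $t$-data. For large $t$, the $t$-data determine the instance. The $(e+1)$-data amount to the patterns at the levels. We proceed by descending induction on $t\geq e+1$. Assuming that $\chi$ depends only on the $(t+1)$-data, we refine the box in two steps so that it depends only on the $t$-data.

Suppose first that $\sigma(n)=t$ for some $n$ with $V_n\neq\emptyset$. The alphabets $\Sigma_{n,\ell}$ have not been changed so far, so they have at least $r(t,t-e)$ elements. Apart from the record for $n$, the $(t+1)$-data consist of a part of the $t$-data and possibly the pattern at $t$. So this remainder takes at most $\gamma_t\beta_t^{\,td_t}$ values. Blocks with different indices vary independently. Hence we can colour each assignment of values to the variables of the $n$-blocks by the function which sends the remainder to the value of $\chi$. By \ref{numbers}(1), we can shrink the alphabets $\Sigma_{n,\ell}$ to size exactly $r(t,t-e-1)$ so that this colour depends only on the pattern at $n$. After this step, or at once if there is no such $n$, $\chi$ depends only on the $t$-data and the pattern at $t$.

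Suppose next that $t\in\dom\sigma$. Since $\sigma(t)\geq t$, the alphabets $\Sigma_{t,\ell}$ have already been shrunk to a common size, which exceeds $|S|$. So every element of $\Pi^{V_t}$ occurs as a pattern at $t$, where $\Pi$ is the set of patterns of $S$-tuples. We have $|\Pi|\leq\beta_t^{\,t}$ and $|V_t|\geq d(t,t-e)$. Colour each element of $\Pi^{V_t}$ by the function which sends the $t$-data to the value of $\chi$. By \ref{numbers}(2), we get sets $W_1,\dots,W_d$, where $d=d(t,t-e-1)$, and patterns $\pi_\ell$. Choose $x_\ell\in\Sigma_{t,\ell}^S$ with $\pat(x_\ell)=\pi_\ell$. Keep in $P_{u,t}$ only the blocks $w_t$ such that
\begin{itemize}
\item $w_t(\ell)=x_\ell(u)$ for $\ell\in V_t\setminus\bigcup_kW_k$, and
\item for each $k$, the rank of $w_t(\ell)$ in $\Sigma_{t,\ell}$ is the same for all $\ell\in W_k$.
\end{itemize}
The new variables are the minima of the sets $W_k$. Replacing values by their ranks preserves patterns, so $\chi$ now depends only on the $t$-data.

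The box obtained after the step $t=e+1$ satisfies (B1)--(B3) for $e+1$.
\end{proof}

\section{Good diagrams of standard systems}
Let $T$ be the complete theory of the standard model of arithmetic. By \ref{facts}(2) and (3), $T$ has a countable nonstandard model $M$ with $T\in\SSy(M)$ and $T'\notin\SSy(M)$. Let $g$ be a $T$-recursive injective enumeration of $T'$. The set of pairs $(g(s),\langle g(s),s\rangle)$ belongs to $\SSy(M)$. By overspill, it is the trace of the graph of an $M$-finite injective partial function $\sigma$ with $\sigma(n)\geq n$. For standard $n$, the value $\sigma(n)$ is defined and standard iff $n\in T'$.

\begin{lemma}\label{coinitial}
For each nonstandard $m\in M$ there are infinitely many standard $n$ such that $\sigma(n)$ is defined, nonstandard and smaller than $m$.
\end{lemma}
\begin{proof}
Otherwise the set $\{n\in\omega\cap\dom\sigma\mid\sigma(n)<m\}$, which belongs to $\SSy(M)$, differs from $T'$ by a finite set.
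\end{proof}

Lemma \ref{ramsey} is a true arithmetical sentence, so it holds in $M$. From now on, words and boxes are taken in $M$, for the function $\sigma$ just chosen. A box, with a specified degree and set of levels, is \emph{admissible} if the degree is standard and $\sigma(n)$ is nonstandard for every level $n$. We can raise the degree of an admissible box, or apply \ref{ramsey} to it, any finite number of times.

Call a subset of $M$ \emph{separated} if it is bounded above by a standard number or bounded below by a nonstandard element of $M$.

\begin{lemma}\label{separate}
Let $p$ be an admissible box, $\tau$ a definable function from its instances to $M$, and $\pi$ a choice of patterns at its levels. Then $p$ has an admissible refinement, with the same levels, such that the values of $\tau$ on its instances with patterns $\pi$ form a separated set.
\end{lemma}
\begin{proof}
Let $e$ be the degree of $p$. In $M$, take the least $m$ for which $p$ has a refinement of degree $e+1$, with the same levels, such that $\tau\leq m$ on all its instances with patterns $\pi$. If $m$ is standard, we are done. Otherwise apply \ref{ramsey} to $p$ and the truth value of $\tau<m$. This truth value is constant on the instances with patterns $\pi$ of the resulting box. By the minimality of $m$, we have $\tau\geq m$ on them.
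\end{proof}

Enumerate the nonstandard elements of $M$ as $m_j$, the formulas with parameters in $M$ as $\varphi_j$, and the definable functions $M^r\to M$, of all arities $r$, as $\tau_j$, where $j<\omega$. Let $2^k$ denote the set of binary strings of length $k$.

\begin{lemma}\label{fusion}
There are standard numbers $n_0<n_1<\cdots$ and $\ell_0,\ell_1,\dots$, and admissible $2^k$-boxes $p_k=(P^k_{u,n})$ with levels $n_0,\dots,n_{k-1}$ and $V_{n_i}=\{\ell_i\}$, such that
\begin{enumerate}
\item[(F1)] $P^{k+1}_{u,n}\subseteq P^k_{u|k,n}$ for $u\in2^{k+1}$,
\item[(F2)] $\sigma(n_k)<m_j$ for $j\leq k$.
\end{enumerate}
Moreover, let $j<k$, let $u_1,\dots,u_r\in2^k$ be distinct, where $r$ is the relevant arity, and let $w^s$ range over $P^k_{u_s}$. Then
\begin{enumerate}
\item[(F3)] the truth of $\varphi_j(w^1,\dots,w^r)$ depends only on the patterns of the tuples $(w^s_{n_i}(\ell_i))_{s\leq r}$, for $i<k$,
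\item[(F4)] for each choice of these patterns, the values $\tau_j(w^1,\dots,w^r)$ form a separated set.
\end{enumerate}
\end{lemma}
\begin{proof}
The box containing all words, with all positions as variables and with the variables of $V_0$ then fixed, has degree $1$ and no levels. Take it for $p_0$.

Given $p_k$, raise its degree to some $e\geq2^{k+1}$. Form a $2^{k+1}$-box by giving each string the sets of its predecessor. By \ref{coinitial}, there is a standard $n_k\geq e$ such that $\sigma(n_k)$ is nonstandard and satisfies (F2). Raise the degree to $n_k$. By (B1), there is $\ell_k\in V_{n_k}$, and it is standard because $\ell_k<d_{n_k}$. Fix all other variables in $V_{n_k}$. The resulting box is admissible of degree $n_k+1$, with the new level $n_k$.

Conditions (F3) and (F4) for $k+1$ make finitely many demands. Each is met by applying \ref{ramsey} or \ref{separate}, and is preserved by further refinements with the same levels. Here we regard $(w^1,\dots,w^r)$ as part of an instance, by giving every other string the word in which all variables have the value $0$. The patterns of this instance at the levels are determined by those of the $r$-tuple.
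\end{proof}

\begin{nota}\label{generators}
For $x\in2^\omega$ and $y\in\{0,1,2\}^\omega$, let $w_k(x,y)$ be the following word in $P^k_{x|k}$. For $i<k$, the variable $\ell_i$ of its $n_i$-block takes the element of rank $y(i)$ in the corresponding alphabet of $p_k$, where $0$ has rank $0$. All its other variables take the value $0$.

Let $M^*$ be the ultrapower of $M$ by a non-principal ultrafilter on $\omega$, and let $w(x,y)\in M^*$ be the class of the sequence $(w_k(x,y))_k$. For a finite tuple $\bar c$ in $M^*$, let $H(\bar c)$ consist of the values at $\bar c$ of the functions $\tau_j$. Since PA has definable Skolem functions, $H(\bar c)$ is a countable elementary submodel of $M^*$ containing $M$. Its standard system depends only on the type of $\bar c$ over $M$.
\end{nota}

\begin{lemma}\label{types}
Let $x_1,\dots,x_r\in2^\omega$ be distinct and $\bar c=(w(x_s,y_s))_{s\leq r}$.
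\begin{enumerate}
\item The type of $\bar c$ over $M$ is determined by $x_1,\dots,x_r$ and the sequence of the patterns $\pat(y_1(i),\dots,y_r(i))$, $i<\omega$.
\item Every nonstandard element of $H(\bar c)$ is greater than $\sigma(n_i)$ for almost all $i$.
\item If $y$ differs from $y_1$ at finitely many $i$ only, and $y(i)\in\{0,y_1(i),\dots,y_r(i)\}$ for each such $i$, then $w(x_1,y)\in H(\bar c)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $i<k$, the values of the words $w_k(x_s,y_s)$ at the variable $\ell_i$ of the $n_i$-block have the pattern $\pat(y_1(i),\dots,y_r(i))$. For large $k$, the strings $x_s|k$ are distinct. So (1) follows from (F3) and \L o\'s's theorem.

(2) Let the element be $\tau_j(\bar c)$, and fix $k>j$ such that the strings $x_s|k$ are distinct. For $k'\geq k$, we have $w_{k'}(x_s,y_s)\in P^k_{x_s|k}$, and the patterns at $n_0,\dots,n_{k-1}$ do not depend on $k'$. By (F4), the values of $\tau_j$ on these tuples form a separated set. Since $\tau_j(\bar c)$ is nonstandard, it is at least some $m_{j'}$. Now use (F2).

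(3) Suppose that $y(i)\neq y_1(i)$ and $k>i$. The $n_i$-block of $w_k(x_1,y)$ is the unique member of $P^{i+1}_{x_1|(i+1),n_i}$ with a certain value at $\ell_i$. This value is $0$ if $y(i)=0$, and it is $w_k(x_s,y_s)_{n_i}(\ell_i)$ if $y(i)=y_s(i)$. All other blocks agree with those of $w_k(x_1,y_1)$. So, for large $k$, one definable function, independent of $k$, sends $(w_k(x_s,y_s))_{s\leq r}$ to $w_k(x_1,y)$.
\end{proof}

\begin{theo}\label{realize}
Every system with $|A\cup B|\leq\cont$ is carried by a Scott set of size at most $|A\cup B|+\aleph_0$.
\end{theo}
\begin{proof}
Regard $A\cup B$ as a subset of $2^\omega$ which omits two points $o_1,o_2$. For a finite $s\subseteq A\cup B$ and $x\in s$, define $y^s_x\in\{0,1,2\}^\omega$ as follows. If $i\notin U_x$, put $y^s_x(i)=0$. If $a\in s\cap A$ and $i\in U_a$, put $y^s_a(i)=1$. If $b\in s\cap B$ and $i\in U_b$, put
$$
y^s_b(i)=\begin{cases}1&\text{if $i\in Z_{ab}$ for some $a\in s\cap A$,}\\2&\text{otherwise.}\end{cases}
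$$

Let $s\subseteq t$ be finite. We claim that
\begin{equation}\label{agree}
\pat\bigl((y^s_x(i))_{x\in s}\bigr)=\pat\bigl((y^t_x(i))_{x\in s}\bigr)\quad\text{for almost all }i.
\end{equation}
Indeed, for almost all $i$ there is at most one $a\in t\cap A$ with $i\in U_a$ and at most one $b\in t\cap B$ with $i\in U_b$. For such $i$, the two tuples are equal unless both $a$ and $b$ exist, $b\in s$ and $a\notin s$. In that case each tuple has its only non-zero entry at $b$, and so the patterns agree.

For $h<\omega$, let $\bar c(s,h)$ be the tuple which consists of
\begin{itemize}
\item the elements $w(x,y)$, for $x\in s$, where $y$ is $y^s_x$ with its first $h$ values replaced by $0$,
\item the elements $w(o_q,y)$, for $q=1,2$, where $y(i)=q$ for $i<h$ and $y(i)=0$ for $i\geq h$.
\end{itemize}
By \ref{types}(3), $H(\bar c(s,h))\subseteq H(\bar c(s,h'))$ for $h\leq h'$. Hence
$$
\cx_s=\bigcup_{h<\omega}\SSy\bigl(H(\bar c(s,h))\bigr)
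$$
is a countable Scott set. Let $s\subseteq t$. By (\ref{agree}) and \ref{types}(1), for all large $h$ the tuple $\bar c(s,h)$ has the same type over $M$ as the corresponding subtuple of $\bar c(t,h)$. Therefore $\cx_s\subseteq\cx_t$. So we have a directed diagram indexed by the finite subsets of $A\cup B$, and its union $\cx$ is a Scott set of the required size.

It remains to verify \ref{carry}. Put $z_i=\langle n_i,\ell_i\rangle$ and
$$
K=\{\langle n,\ell\rangle\mid n\in\omega\cap\dom\sigma,\ \sigma(n)\text{ is standard},\ \ell<d_n\}.
$$
If $\sigma(n)$ is standard, then $n$ is never a level. The degrees of the boxes $p_k$ tend to infinity, so $P^k_{x|k,n}$ is eventually a fixed singleton, by (B2) and (F1). Hence, for $\langle n,\ell\rangle\in K$, the value
$$
f_x(\langle n,\ell\rangle)=w(x,y)_n(\ell)
$$
does not depend on $y$. It is standard, being smaller than $r_{\sigma(n)}$.

Let $\Gamma_x$ be the trace on $\omega^3$ of the set of all triples
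$$
\bigl(\langle n,\ell\rangle,\ \sigma(n),\ w(x,y)_n(\ell)\bigr),\qquad n\in\dom\sigma,\ \ell<d_n.
$$
Such a triple is standard iff $\sigma(n)$ is. Thus $\Gamma_x$ does not depend on $y$, belongs to $\cx_{\{x\}}$ and satisfies (C1).

For $s=\{a,b\}$, let $G_{ab}\in\cx_s$ be the trace of the set
$$
\{\langle n,\ell\rangle\mid n\in\dom\sigma,\ \ell<d_n,\ w(a,y^s_a)_n(\ell)=w(b,y^s_b)_n(\ell)\},
$$
which is definable in $H(\bar c(s,0))$. Then (C2) holds. Moreover, $z_i\in G_{ab}$ iff $y^s_a(i)=y^s_b(i)$. For $i\in U_a\cap U_b$, this means that $i\in Z_{ab}$, and (C3) follows.

Finally, let $K\subseteq Y\in\cx$. Then $Y$ is the trace of a set $\widehat Y$ definable in some $H=H(\bar c(s,h))$. For every standard $m$, the model $H$ satisfies
$$
\forall n\in\dom\sigma\ \ \forall\ell<d_n\ \ \bigl(\sigma(n)<m\to\langle n,\ell\rangle\in\widehat Y\bigr).
$$
By overspill, this holds for some nonstandard $m\in H$. By \ref{types}(2), $\sigma(n_i)<m$ for almost all $i$, and then $z_i\in Y$. This proves (C4).
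\end{proof}

\begin{rem}\label{uniform}
Once $A\cup B$ is placed in $2^\omega$, the objects $K$, $z_i$, $f_x$ and $\Gamma_x$ do not depend on the system. The Scott set $\cx_A=\bigcup_{s\subseteq A}\cx_s$ depends only on the sets $U_a$, $a\in A$.
\end{rem}

\section{Applications}
By Luzin's theorem \cite{L}, there are an almost disjoint family $(L_a)_{a\in A}$ of subsets of $\omega$, with $|A|=\aleph_1$, and a subset $A_0\subseteq A$ with the following property. There is no $X\subseteq\omega$ such that $L_a\setminus X$ is finite for all $a\in A_0$ and $L_a\cap X$ is finite for all $a\in A\setminus A_0$.

Let $B\subseteq2^\omega$ be disjoint from $A$. We identify the set of finite binary strings with $\omega$, and put
$$
U_a=\{u\mid |u|\in L_a\},\qquad U_b=\{b|k\mid k<\omega\}.
$$
For $W\subseteq B$, let $Z_{ab}=U_a\cap U_b$ if $a\in A_0$ or $b\in W$, and $Z_{ab}=\emptyset$ otherwise. This is a system, which we denote by $\mathfrak S_W$. A solution $(g_x)$ \emph{induces} equivalence relations $\sim_u$ on $A$, where $a\sim_ua'$ iff $g_a(u)=g_{a'}(u)$.

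\begin{lemma}\label{luzin}
If a solution of $\mathfrak S_W$ and a solution of $\mathfrak S_{W'}$ induce the same relations $\sim_u$ for all $u$, then $W=W'$.
\end{lemma}
\begin{proof}
Let $(g_x)$ and $(g'_x)$ be the solutions and suppose that $b\in W\setminus W'$. Put
$$
C_k=\{a\in A\mid g_a(b|k)=g_b(b|k)\},
$$
and define $C'_k$ in the same way from $(g'_x)$. Each of these two sets is empty or a class of $\sim_{b|k}$. So they are equal as soon as they meet. Let $X=\{k\mid C_k=C'_k\}$. If $a\in A_0$, then $a\in C_k\cap C'_k$, and so $k\in X$, for almost all $k\in L_a$. If $a\notin A_0$, then $a\in C_k\setminus C'_k$, and so $k\notin X$, for almost all $k\in L_a$. This contradicts the choice of $A_0$.
\end{proof}

\begin{theo}\label{main}
Let $\kappa\leq\cont$ and $2^{\aleph_1}<2^\kappa$. Then there is a Scott set of size at most $\kappa$ which is not the standard system of any model of PA.
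\end{theo}
\begin{proof}
Take $|B|=\kappa$. There are only $2^{\aleph_1}$ countable sequences of equivalence relations on $A$. By \ref{luzin}, at most $2^{\aleph_1}$ sets $W\subseteq B$ give a system with a solution. So some $\mathfrak S_W$ has none. Since $\aleph_1<\kappa\leq\cont$, the result follows from \ref{realize} and \ref{obstruction}.
\end{proof}

\begin{coro}\label{independent}
The statement that every Scott set is the standard system of a model of PA is independent of ZFC. It fails if $2^{\aleph_0}=2^{\aleph_1}$, in particular under Martin's axiom with $\neg$CH, and under PFA.
\end{coro}
\begin{proof}
It holds under CH by \ref{facts}(4). If $2^{\aleph_0}=2^{\aleph_1}$, apply \ref{main} with $\kappa=\cont$.
\end{proof}

Ehrenfeucht's lemma says that if $N$ is a countable nonstandard model of PA, $\cx\supseteq\SSy(N)$ is a Scott set and $X\in\cx$, then $N$ has an elementary extension $N'$ with $X\in\SSy(N')\subseteq\cx$ (see \cite{G}). The next result needs no hypothesis beyond ZFC.

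\begin{coro}\label{ehr}
Ehrenfeucht's lemma fails for some model of size $\aleph_1$.
\end{coro}
\begin{proof}
Let $B=\{b\}$. Let $\cx^0$ and $\cx^1$ be the Scott sets constructed in \ref{realize} for $\mathfrak S_\emptyset$ and $\mathfrak S_B$. By \ref{uniform}, both contain $\cx_A$ and $\Gamma_b$. By \ref{facts}(4), $\cx_A=\SSy(N)$ for some model $N$ of size at most $\aleph_1$. Using \ref{obstruction}(1), choose definable extensions $h_a:N\to N$ of the functions $f_a$, $a\in A$.

Suppose that, for $\varepsilon=0,1$, there is an elementary extension $N^\varepsilon$ of $N$ with $\Gamma_b\in\SSy(N^\varepsilon)\subseteq\cx^\varepsilon$. Interpret the functions $h_a$ in $N^\varepsilon$, and extend $f_b$ there by \ref{obstruction}(1). By \ref{obstruction}(2), we get solutions of $\mathfrak S_\emptyset$ and $\mathfrak S_B$ with the same functions $g_a$ for $a\in A$. This contradicts \ref{luzin}. So the lemma fails for $N$, which therefore has size exactly $\aleph_1$.
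\end{proof}

If CH fails and $2^{\aleph_1}<2^{\aleph_2}$, then \ref{main} gives a counterexample of size $\aleph_2$, the least size allowed by \ref{facts}(4). Such an example can also be obtained without an assumption on $2^{\aleph_1}$.

\begin{theo}\label{cohen}
Assume that CH fails. After adding one Cohen real, there is a Scott set of size $\aleph_2$ which is not the standard system of any model of PA.
\end{theo}
\begin{proof}
In the ground model, take disjoint sets $A,B\subseteq2^\omega$ of sizes $\aleph_1$ and $\aleph_2$. Force with the finite sequences $(u_i,v_i)_{i<k}$ of pairs of binary strings such that $|u_i|,|v_i|\geq i$. This poset is countable and atomless, so it is Cohen forcing. From the generic sequence define
\begin{gather*}
U_a=\{i\mid u_i\subseteq a\},\qquad U_b=\{i\mid v_i\subseteq b\},\\
Z_{ab}=\{i\in U_a\cap U_b\mid a(|u_i|)\cdot b(|v_i|)=0\}.
\end{gather*}
This is a system because $|u_i|,|v_i|\geq i$. By \ref{realize}, \ref{obstruction} and \ref{facts}(4), it suffices to show that it has no solution.

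Suppose that $p$ forces $(\dot g_x)$ to be a solution. For each pair $(a,b)$, choose an extension $p_{ab}$ of $p$ which forces the equivalence in \ref{system} for all $i\in U_a\cap U_b$ with $i\geq|p_{ab}|$. For each $b$ there is a condition $q$ such that $p_{ab}=q$ for uncountably many $a$. Among these $a$, choose $a\neq a'$ which agree on the first $|q|$ places. There are only $\aleph_1$ triples $(q,a,a')$, so one triple is chosen for infinitely many $b$. Two of them, $b\neq b'$, agree on the first $k=|q|$ places.

Extend $q$ by letting $u_k$ be the longest common initial segment of $a$ and $a'$, and $v_k$ that of $b$ and $b'$. This condition forces that $k$ belongs to $U_a$, $U_{a'}$, $U_b$ and $U_{b'}$, and to exactly three of the sets $Z_{ab}$, $Z_{ab'}$, $Z_{a'b}$, $Z_{a'b'}$. So it forces exactly three of the four corresponding equalities between $\dot g_a(k),\dot g_{a'}(k)$ and $\dot g_b(k),\dot g_{b'}(k)$. But any three of them imply the fourth.
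\end{proof}

\begin{rem}
(1) Our Scott sets are not arithmetically closed. The set $K$ is recursively enumerable in a member of $\cx$, while $K\notin\cx$ by (C4), since no $z_i$ belongs to $K$. So there is no conflict with \cite{G}, and the problem for arithmetically closed Scott sets is not settled here.

(2) We do not know whether a positive answer to Scott's problem implies CH. By \ref{main}, it implies $2^{\aleph_1}=2^{\cont}$. By \ref{realize} and \ref{obstruction}, it also implies that every system of size at most $\cont$ has a solution.
\end{rem}

\begin{thebibliography}{DKLM}
\bibitem[AB]{AB} A. Avil\'es and C. Brech, \emph{A Boolean algebra and a Banach space obtained by push-out iteration}, Topology Appl. 158 (2011), 1534--1550.
\bibitem[DKLM]{DKLM} A. Dolich, J. F. Knight, K. Lange and D. Marker, \emph{Representing Scott sets in algebraic settings}, Arch. Math. Logic 54 (2015), 631--637.
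\bibitem[G]{G} V. Gitman, \emph{Scott's problem for proper Scott sets}, J. Symbolic Logic 73 (2008), 845--860.
\bibitem[GRS]{GRS} R. L. Graham, B. L. Rothschild and J. H. Spencer, \emph{Ramsey Theory}, 2nd ed., Wiley 1990.
\bibitem[JS]{JS} C. G. Jockusch and R. I. Soare, \emph{$\Pi^0_1$ classes and degrees of theories}, Trans. Amer. Math. Soc. 173 (1972), 33--56.
\bibitem[J]{J} F. B. Jones, \emph{Concerning normal and completely normal spaces}, Bull. Amer. Math. Soc. 43 (1937), 671--677.
\bibitem[Ka]{Ka} R. Kaye, \emph{Models of Peano Arithmetic}, Oxford University Press 1991.
\bibitem[KP]{KP} L. A. S. Kirby and J. B. Paris, \emph{Initial segments of models of Peano's axioms}, Lecture Notes in Math. 619, Springer 1977, 211--226.
\bibitem[KN]{KN} J. Knight and M. Nadel, \emph{Models of arithmetic and closed ideals}, J. Symbolic Logic 47 (1982), 833--840.
\bibitem[L]{L} N. N. Luzin, \emph{On subsets of the series of natural numbers}, Izv. Akad. Nauk SSSR Ser. Mat. 11 (1947), 403--410.
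\bibitem[MRV]{MRV} M. Makkai, J. Rosick\'y and L. Vok\v r\'\i nek, \emph{On a fat small object argument}, Adv. Math. 254 (2014), 49--68.
\bibitem[My]{My} J. Mycielski, \emph{Independent sets in topological algebras}, Fund. Math. 55 (1964), 139--147.
\bibitem[R]{R} J. Rosick\'y, \emph{On the uniqueness of cellular injectives}, Math. Proc. Cambridge Philos. Soc. 167 (2019), 489--504.
\bibitem[Sc]{Sc} D. Scott, \emph{Algebras of sets binumerable in complete extensions of arithmetic}, Proc. Sympos. Pure Math. 5, Amer. Math. Soc. 1962, 117--121.
\bibitem[Sh]{Sh} S. Shelah, \emph{Primitive recursive bounds for van der Waerden numbers}, J. Amer. Math. Soc. 1 (1988), 683--697.
\end{thebibliography}

\end{document}
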